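\documentclass{amsart}

\usepackage[utf8]{inputenc}
\usepackage{mathtools,amssymb}
\usepackage[colorlinks=true]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\E}{\mathbb{E}}
\newcommand{\Prb}{\mathbb{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\pp}{\mathsf{p}}

\title[The Batchelor Scale with Finitely Many Forced Modes]{The Batchelor Scale up to Logarithms for Navier--Stokes Flows with Finitely Many Forced Modes}
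\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider a passive scalar on the two-dimensional torus, transported by the Navier--Stokes equations with white-in-time forcing on finitely many Fourier modes. Under the Hairer--Mattingly condition, and at every viscosity, we prove that the almost sure exponential dissipation rate of every nonzero scalar is bounded by a fixed power of $\ln(2/\kappa)$, where $\kappa$ is the diffusivity. This is the Batchelor scale conjecture up to a logarithmic factor. The previous bound for Navier--Stokes flows was $\kappa^{-3-\epsilon}$ and required noise on every mode. The same estimate holds for any uniformly analytic flow once a four-mode Ornstein--Uhlenbeck field is added to it, even with amplitude an arbitrary power of $\kappa$. The proof uses derivatives with respect to the noise to embed the conservation of the mean into the mean-zero dynamics, and then applies subharmonicity.

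\smallskip
\noindent\textbf{Keywords:} advection-diffusion, Lyapunov exponent, Batchelor scale, degenerate noise.

\medskip
\noindent\textbf{2020 MSC: 35Q35, 37H15, 60H15, 76F25.}
\end{abstract}

\maketitle

\section{Introduction}
Let $\theta_t$ solve the advection--diffusion equation
\begin{equation}\label{eq:scalar}
    \partial_t\theta_t=\kappa\Delta\theta_t-u_t\cdot\nabla\theta_t
\end{equation}
on $\T^2=[-\pi,\pi]^2$, with diffusivity $\kappa\in(0,1]$ and a random divergence-free velocity $u_t$. The initial condition is a nonzero element of $L^2_0$, the space of real square-integrable functions with mean zero, and $\|\cdot\|$ is the $L^2$ norm for normalized Lebesgue measure. Stirring creates small scales and diffusion removes them. Batchelor \cite{Batchelor} predicted that the two effects balance at the length $\sqrt\kappa$.

This prediction can be stated in terms of the (lower) Lyapunov exponent
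\[
    \lambda_\kappa(\theta_0)\coloneqq\liminf_{t\to\infty}\frac1t\ln\|\theta_t\|\,.
\]
Indeed, the energy identity reads
\begin{equation}\label{eq:energy}
    \ln\frac{\|\theta_0\|}{\|\theta_T\|}=\kappa\int_0^Tq_t^2\,\dd t\,,\qquad q_t\coloneqq\frac{\|\nabla\theta_t\|}{\|\theta_t\|}\,,
\end{equation}
so a typical frequency $q_t\sim\kappa^{-1/2}$ corresponds to $-\lambda_\kappa\asymp1$. Upper bounds on $\lambda_\kappa$ come from mixing. For the stochastic Navier--Stokes equations with nondegenerate noise, $\lambda_\kappa\lesssim-1$ is proved in \cite{BBPS}, and exponential mixing with finitely many forced modes is proved in \cite{CR}. The lower bound $\lambda_\kappa\gtrsim-1$ is known as the Batchelor scale conjecture \cite{MD,HPRY}. Some genericity is needed for it, since there are bounded flows on $\T^2$, and uniformly smooth flows on $\T^4$, with superexponentially decaying solutions \cite{Rowan}.

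When $u_t$ itself is white in time, the conjecture was proved for a four-mode model by Chemnitz and Chemnitz \cite{CC}, and for arbitrary finite sets of modes by Stacy \cite{Stacy}. Those proofs rest on the sign of an It\^o correction in the equation for the low modes of $\theta_t$. There is no such correction when $u_t$ solves a fluid equation. For the stochastic Navier--Stokes equations, Hairer, Punshon-Smith, Rosati and Yi \cite{HPRY} bound the top exponent below by $-C_\epsilon\kappa^{-3-\epsilon}$, and Punshon-Smith and Rosati \cite{PSR} show that every initial condition attains the top exponent. Both papers need power-law noise on all Fourier modes, so that the noise can move mass from any frequency directly to the lowest ones. Improving the exponent $3$ to the conjectured value $0$, and allowing finitely many forced modes, are both listed as open problems in \cite[Section 1.5]{HPRY}. We treat the two problems together, at the price of a logarithm.

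Fix a finite symmetric set $I\subset\Z^2\setminus\{0\}$ and put
\[
    \omega_t\coloneqq\sum_{k\in I}\sigma_kf_kW^k_t\,,\qquad H_I\coloneqq\operatorname{Span}\{f_k\mid k\in I\}\,.
\]
Here $\sigma_k>0$, the $W^k$ are independent real Brownian motions, and $(f_k)_{k\neq0}$ is the real Fourier basis, in which each pair $\pm k$ labels a sine and a cosine. The Navier--Stokes equations with viscosity $\nu>0$, in vorticity form, are
\begin{equation}\label{eq:sns}
    \dd w_t=(\nu\Delta w_t-\cK w_t\cdot\nabla w_t)\,\dd t+\dd\omega_t\,,\qquad w_0\in L^2_0\,,
\end{equation}
where the Biot--Savart operator acts on $e_k(x)\coloneqq e^{\ii k\cdot x}$ by $\cK e_k=\ii k^\perp|k|^{-2}e_k$, with $k^\perp=(k_2,-k_1)$.

\begin{theorem}\label{thm:main}
There is an absolute constant $p$ such that the following holds whenever $\nu>0$ and $\operatorname{Span}_\Z(I)=\Z^2$.
\begin{enumerate}
    \item Suppose $I$ contains two vectors of different lengths, and let $u_t=\cK w_t$, where $w_t$ solves \eqref{eq:sns}. There is a constant $C_0$, depending only on $\nu$, $I$ and the $\sigma_k$, such that for all $\kappa\in(0,1]$, all $w_0\in L^2_0$ and all nonzero $\theta_0\in L^2_0$,
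    \begin{equation}\label{eq:main}
        \lambda_\kappa(\theta_0)\geq-C_0\Big(\ln\frac2\kappa\Big)^p\quad\text{a.s.}
    \end{equation}
    \item Let $b_t$ be a deterministic divergence-free field, measurable in $t$, with $\sup_t\sum_ke^{r|k|}|\hat b_t(k)|<\infty$ for some $r>0$. Let $u_t=b_t+\epsilon\cK w_t$, where $\dd w_t=\nu\Delta w_t\,\dd t+\dd\omega_t$ and $w_0\in H_I$. There is a constant $C_0$, now also depending on $b$, such that for all $\epsilon,\kappa\in(0,1]$ and all nonzero $\theta_0\in L^2_0$,
    \[
        \lambda_\kappa(\theta_0)\geq-C_0\Big(\ln\frac2{\epsilon\kappa}\Big)^p\quad\text{a.s.}
    \]
\end{enumerate}
\end{theorem}

\begin{remark}
The assumption in the first case is the one under which Hairer and Mattingly \cite{HM} prove unique ergodicity. It holds for $I=\{\pm(1,0),\pm(1,1)\}$ and places no restriction on the Reynolds number. The top Lyapunov exponent is at least $\lambda_\kappa(\theta_0)$, so it satisfies \eqref{eq:main} too. By \eqref{eq:energy}, an equivalent form of \eqref{eq:main} is
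\[
    \limsup_{T\to\infty}\frac1T\int_0^T\frac{\|\nabla\theta_t\|^2}{\|\theta_t\|^2}\,\dd t\leq\frac{C_0}\kappa\Big(\ln\frac2\kappa\Big)^p\quad\text{a.s.}
\]
\end{remark}

\begin{remark}
The second case makes no mixing or stationarity assumption on $b$, and one may take, say, $\epsilon=\kappa^{100}$. Thus any uniformly analytic flow which dissipates at a rate much larger than $(\ln\kappa^{-1})^p$ stops doing so under a polynomially small perturbation of four modes.
\end{remark}

\begin{remark}
We do not prove the conjecture in its exact form, which would be $p=0$. Our value of $p$ is large, and we have not tried to optimize it.
\end{remark}

The proof starts from the fact that \eqref{eq:scalar} conserves the mean, so that there is no decay at all on the full space $L^2$. The identity on $L^2$ can be written as $\sum_{j=1}^3A_jB_j$, where the differential operators $B_j$ take values in $L^2_0$ and the $A_j$ annihilate constants. We commute each $A_j$ through a short stretch of the evolution, which turns it into an operator $\hat A_j$. The evolution on $L^2$ is then reproduced by the evolution on $L^2_0$, interleaved with the operators $B_{j'}\hat A_j$. These operators are polynomials in the forced vector fields, so they can be realized as derivatives with respect to the noise. By Cauchy's estimates, some very small \emph{complex} perturbation of the noise therefore makes the scalar decay slowly. Subharmonicity transfers this to the typical real noise. Since \eqref{eq:sns} may be chaotic, all perturbations have to be stabilized by a feedback.

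Several ingredients are borrowed. The feedback is built from the control in \cite{HM}. Generating Lie brackets by short, strong forcing is a standard device in the control of fluids \cite{AS,GHM}. The use of subharmonicity to bound Lyapunov exponents from below goes back to Herman \cite{Herman}, and we reduce a Remez inequality to one variable as in \cite{BG}.

Section \ref{sec:key} proves a lower bound on $\|\theta_n\|$ which holds with high probability at a large finite time $n$ (Lemma \ref{lem:key}). Section \ref{sec:proof} deduces Theorem \ref{thm:main} by restarting that estimate at stopping times. Appendix \ref{sec:appendix} contains the parabolic estimates, the results of \cite{HM}, and the Remez inequality that we use.

\section{Key Estimate}\label{sec:key}
Throughout this section we are in the first case of Theorem \ref{thm:main}. Our aim is the following finite-time estimate.

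\begin{lemma}\label{lem:key}
There are absolute constants $p\geq1$ and $c\in(0,1)$, and a constant $n_1$ depending only on $\nu$, $I$ and the $\sigma_k$, with the following property. If $n\geq\max(n_1,\kappa^{-1})$ is an integer, $\|w_0\|\leq\ln n$, and $q_0\leq n^c$, then
\[
    \Prb\Big(\|\theta_n\|<e^{-n(\ln n)^p}\|\theta_0\|\Big)\leq n^{-9}\,.
\]
\end{lemma}

We assume these hypotheses from now on, and enlarge $n_1$ without comment. Set
\[
    L\coloneqq\lceil\ln n\rceil\,,\quad\delta\coloneqq L^{-20}\,,\quad\gamma\coloneqq L^{-21}\,,\quad s\coloneqq n^{-2}\,,\quad t_i\coloneqq L^{-6}+i\delta\,,\quad w^i\coloneqq w_{t_i}\,.
\]
Every positive integer is one of the $t_i$. Define $i_*\leq nL^{20}$ by $t_{i_*}=n$, and call $[t_i,t_{i+1}]$ the $i$th \emph{step}. The letter $C$ denotes absolute constants, whereas the constants in $\lesssim$ may depend on $\nu$, $I$ and the $\sigma_k$. We write $\Gamma$ for a deterministic quantity of the form $\exp(L^C)$, which may change from line to line.

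Function spaces are complexified whenever needed, and $P_N$ is the projection onto the modes $|k|\leq N$. For $r\geq0$ let $|f|_r\coloneqq\sum_ke^{r|k|}|\hat f(k)|$. Then $\|f\|\leq|f|_0$, $|\cK w|_r\leq|w|_r$, and
\[
    |u\cdot\nabla f|_r\leq|u|_r|\nabla f|_r\,,\qquad|\nabla f|_r\leq\frac{|f|_{r'}}{r'-r}\,,\qquad|f|_{r/2}\lesssim\frac1r\big\|e^{r|\nabla|}f\big\|\,,
\]
where $r'>r$, and $0<r\leq2$ in the last inequality. Write $V_wf\coloneqq-\cK w\cdot\nabla f$, $V_k\coloneqq V_{e_k}$ and $\cN_kw\coloneqq V_kw+V_we_k$, so that
\begin{equation}\label{eq:modes}
    V_ke_l=\frac{k^\perp\cdot l}{|k|^2}\,e_{k+l}\,,\qquad\cN_ke_l=(k^\perp\cdot l)\big(|k|^{-2}-|l|^{-2}\big)e_{k+l}\,.
\end{equation}

Let $\Omega_0$ be the event that $\|w_t\|\leq2L$ and $\|\omega_t-\omega_{t'}\|\leq L|t-t'|^{1/4}$ for all $t,t'\leq n$ with $|t-t'|\leq1$. By Lemma \ref{lem:HM}(i) and Gaussian tail bounds, $\Prb(\Omega_0^c)\leq n^{-11}$. On $\Omega_0$, Lemma \ref{lem:local} started at time $t-L^{-6}$ gives
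\begin{equation}\label{eq:analytic}
    |w_t|_{L^{-3}}\leq L^5\qquad\text{for }t_0\leq t\leq n\,.
\end{equation}
Let $U_{t,t'}$ be the solution operator of \eqref{eq:scalar} from time $t$ to time $t'$. We let it act on all of $L^2$, and put $U_i\coloneqq U_{t_i,t_{i+1}}$. Let $\cH_i$ be the Cameron--Martin space of the noise on the $i$th step. It consists of the $H_I$-valued paths $h$ with $h_0=0$ whose derivative is square-integrable and supported in that step. Its norm, also written $\|h\|$, is comparable to the $L^2$ norm of $\dot h$.

\begin{lemma}\label{lem:reg}
The following statements hold on $\Omega_0$.
\begin{enumerate}
    \item[(a)] Let $M=L^9$ and $t_0\leq t\leq t'\leq n$. If $0\leq r\leq r'\leq\min\big(r+M(t'-t),\frac\kappa{2M}\big)$, then $|U_{t,t'}f|_{r'}\leq n^2|f|_r$.
    \item[(b)] Solve \eqref{eq:sns} and \eqref{eq:scalar} from complex data $(w,\theta)$ at time $t_i$, with noise $\omega+h$, where $h\in\cH_i$ is complex and $\|w-w^i\|+\|h\|\leq1/n$. The solution $(\tilde w_t,\tilde\theta_t)$ exists on the $i$th step, is holomorphic in the data, and satisfies $\|\tilde\theta_t\|\leq2\|\theta\|$. On the second half of the step,
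    \[
        |\tilde w_t|_{L^{-11}}\leq L^{12}\,,\qquad|\tilde\theta_t|_{8s}\leq\tfrac12n^2\|\tilde\theta_{t-s}\|\leq n^2\|\theta\|\,.
    \]
\end{enumerate}
\end{lemma}

\begin{proof}
If $t'-t\leq\kappa/M^2$, then (a) follows from \eqref{eq:analytic} and Lemma \ref{lem:scalar}(ii). Otherwise, use that the $L^2$ norm is nonincreasing up to time $t'-\kappa/M^2$, and then apply Lemma \ref{lem:scalar}(ii) with a radius growing from $0$ to $\kappa/M$. This gives $|U_{t,t'}f|_{\kappa/2M}\lesssim(M/\kappa)\|f\|$, which is enough because $\kappa\geq1/n$.

For (b), Lemma \ref{lem:local} gives the bound on $\tilde w_t$ for all $t\geq t_i+\delta/4$. Comparing with the real solution $w_t$, it also gives $\|\operatorname{Im}\cK\tilde w_t\|_\infty\lesssim n^{-1}(t-t_i)^{-1/4}$. Hence $\|\tilde\theta_t\|\leq2\|\theta\|$ by Lemma \ref{lem:scalar}(i). Finally, apply Lemma \ref{lem:scalar}(ii) on $[t-s,t]$ with $M=L^{12}$ and a radius growing from $0$ to $L^{12}s$.
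\end{proof}

We now introduce the factorization of the identity. Let $(g_1,g_2,g_3)=(1,\cos x_1,\sin x_1)$ and define
\[
    B_jf\coloneqq\partial_1(g_jf)\,,\qquad A_1\coloneqq\partial_1\,,\qquad A_2\coloneqq-g_2\partial_1\,,\qquad A_3\coloneqq-g_3\partial_1\,.
\]
Since $g_2\partial_1^2(g_2f)+g_3\partial_1^2(g_3f)=\partial_1^2f-f$, we have
\begin{equation}\label{eq:factor}
    A_1B_1+A_2B_2+A_3B_3=\mathrm{Id}\,.
\end{equation}
We say that a differential operator $D=\sum c_{k,\alpha}e_k\partial^\alpha$ has \emph{size} at most $m$ if $|k|,|\alpha|\leq m$ in every term and $\sum|c_{k,\alpha}|\leq e^m$. Similarly, a noncommutative polynomial has size at most $m$ if its degree is at most $m$ and the moduli of its coefficients sum to at most $e^m$. The next lemma recovers $U_i$ from its restriction to $L^2_0$.

\begin{lemma}\label{lem:commute}
On $\Omega_0$, for each $i<i_*$ there are differential operators $\hat A_{i,1},\hat A_{i,2},\hat A_{i,3}$ of size at most $L^9$ such that $\hat A_{i,j}1=0$ and, for every $f$ (of any mean),
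\[
    \Big|\sum_j\hat A_{i,j}U_iB_jf-U_if\Big|_s\leq n^{-20}|f|_s\,.
\]
\end{lemma}

\begin{proof}
Shift time so that the step is $[0,\delta]$, and fix $A=A_j$. Put $N=L^6$, $J=L^2$, $d=2L^8$ and $M=L^9$. Let $\cL_t=\kappa\Delta-u_t\cdot\nabla$ and $\cL'_t=\kappa\Delta-P_Nu_t\cdot\nabla$. Define
\[
    A^{(0)}_t\coloneqq A\,,\qquad A^{(a+1)}_t\coloneqq\int_0^t\big[\cL'_{t'},A^{(a)}_{t'}\big]\dd t'\,,\qquad\hat A_t\coloneqq\sum_{a=0}^JA^{(a)}_t\,.
\]
All of these annihilate constants. For $a\leq J+1$, the operator $A^{(a)}_t$ has order at most $a+1\leq d/N$, and its coefficients have frequencies at most $d$.

For $\Lambda\geq d$ set $\|D\|_\Lambda\coloneqq\sum|c_{k,\alpha}|\Lambda^{|\alpha|}$. If $D$ has order at most $d/N$ and frequencies at most $d$, the Leibniz rule gives
\[
    \|[\Delta,D]\|_\Lambda\lesssim d\Lambda\|D\|_\Lambda\,,\qquad\|[P_Nu_t\cdot\nabla,D]\|_\Lambda\lesssim d\,|u_t|_0\|D\|_\Lambda\,.
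\]
In the second bound we used $\Lambda\big((1+N/\Lambda)^{|\alpha|}-1\big)\leq e|\alpha|N\leq ed$. Given $l\in\Z^2$, take $\Lambda=d+|l|$. By \eqref{eq:analytic}, each commutator with $\cL'_t$ multiplies $\|\cdot\|_\Lambda$ by at most a number $x_l\lesssim L^{16}+L^8\kappa|l|$. Therefore
\[
    \|A^{(a)}_t\|_\Lambda\leq\Lambda\frac{(tx_l)^a}{a!}\leq\Lambda e^{-a}e^{etx_l}\leq\Lambda e^{1-a}e^{\kappa Mt|l|/2}\,.
\]
Taking $l=0$ shows that $\hat A_{i,j}\coloneqq\hat A_\delta$ has size at most $L^9$. The remainder
\[
    R_t\coloneqq[\cL_t,\hat A_t]-\partial_t\hat A_t=[\cL'_t,A^{(J)}_t]-[(u_t-P_Nu_t)\cdot\nabla,\hat A_t]
\]
is now easy to bound. For $r\leq1/d$ we have $|De_l|_r\leq e^{1+r|l|}\|D\|_{d+|l|}$, and $|u_t-P_Nu_t|_r\leq e^{-J}$ by \eqref{eq:analytic}. We absorb the remaining powers of $|l|$ by giving up $s/2$ in the radius, and obtain
\[
    |R_tg|_{\kappa Mt/2}\leq n^Ce^{-L^2}|g|_{s/2+\kappa Mt}\,.
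\]
Differentiating $U_{t,\delta}\hat A_tU_{0,t}$ gives
\[
    U_iAB_jf-\hat A_\delta U_iB_jf=\int_0^\delta U_{t,\delta}R_tU_{0,t}B_jf\,\dd t\,.
\]
Read from right to left, the four operators in the integrand take us through the radii
\[
    s\ \to\ s/2\ \to\ s/2+\kappa Mt\ \to\ \kappa Mt/2\ \to\ \kappa M\delta/2\,,
\]
and $\kappa M\delta/2\geq s$. By Lemma \ref{lem:reg}(a), the total cost is $n^Ce^{-L^2}$. Sum over $j$ and use \eqref{eq:factor}.
\end{proof}

Next we stabilize the fluid. Let $S_i(w,h)$ be the vorticity at time $t_{i+1}$ in Lemma \ref{lem:reg}(b).

\begin{lemma}\label{lem:feedback}
There are a number $\rho=\exp(-L^C)\leq n^{-3}$, deterministic subspaces $\cE_i^0\subset\cH_i$ of dimension at most $\Gamma$, and an event $\Omega_1\subset\Omega_0$ with $\Prb(\Omega_1^c)\leq n^{-10}$, on which the following holds. There are Hilbert norms with $\|\cdot\|\leq\|\cdot\|_i\leq\Gamma\|\cdot\|$, and real linear maps $K_i\colon L^2_0\to\cE^0_i$ of norm at most $(2n\rho)^{-1}$, such that
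\begin{equation}\label{eq:contract}
    \big\|S_i\big(w,K_i(w-w^i)+z\big)-w^{i+1}\big\|_{i+1}\leq(1-\gamma/2)\rho
\end{equation}
for all $i<i_*$, all complex $w$ with $\|w-w^i\|_i<\rho$, and all complex $z\in\cH_i$ with $\|z\|\leq\rho^2$.
\end{lemma}

\begin{proof}
For an integer $j\leq n$ and $k\neq0$, let $\xi^{j,k}$ be the controlled linearized solution of Lemma \ref{lem:HM}(ii), started from $f_k$ at time $j$. By the Markov property and Lemma \ref{lem:HM}(i), the random variable
\[
    \Xi\coloneqq\sum_{j\leq n}\sum_{k\neq0}|k|^{-3}\sum_{j'\geq j}e^{(j'-j)/20}\|\xi^{j,k}_{j'}\|
\]
satisfies $\E\,\Xi\lesssim ne^{\eta_0L^2}$. We take $\Omega_1\coloneqq\Omega_0\cap\{\Xi\leq e^{L^3}\}$.

Consider the linear system $\xi_{a+1}=DS_a(w^a,0)(\xi_a,h_a)$, with $h_a\in\cH_a$ and $h_{i_*}=0$. Define
\[
    \|\xi\|_i^2\coloneqq\min_h\sum_{a=i}^{i_*}e^{2\gamma(a-i)}\big(\|\xi_a\|^2+\|h_a\|^2\big)\,,\qquad\xi_i=\xi\,.
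\]
This is a quadratic form, and the minimizer is linear in $\xi$. To bound it, use no control until the first integer $j>t_i$. By Lemma \ref{lem:local}, the linearization over any time interval of length at most one has norm at most $\Gamma$, and at time $j$ the $k$th Fourier coefficient is at most $\Gamma|k|^{-3}\|\xi\|$. From time $j$ on, use the corresponding superposition of the controls of the $\xi^{j,k}$. Since $\gamma/\delta\leq1/20$, this gives $\|\xi\|_i\leq\Gamma\|\xi\|$ on $\Omega_1$.

Let $K'_i\xi$ be the component $h_i$ of the minimizer. Then
\[
    \|\xi\|_i^2=\|\xi\|^2+\|K'_i\xi\|^2+e^{2\gamma}\|DS_i(w^i,0)(\xi,K'_i\xi)\|_{i+1}^2\,.
\]
Thus $\|K'_i\|\leq\Gamma$, and the linear closed loop contracts by the factor $e^{-\gamma}$. Let $\cE^0_i$ consist of the piecewise linear paths on a uniform partition of the step into $N$ intervals, and let $K_i\xi\in\cE^0_i$ interpolate $K'_i\xi$. Interpolation does not increase the norm, and changes a path $h$ by $\lesssim N^{-1/2}\|h\|$ in the supremum norm. By Lemma \ref{lem:local}, for a large enough $N\leq\Gamma$ the contraction factor increases by at most $\gamma/8$. By Cauchy's estimates, the control $z$ and the nonlinear terms contribute at most $\Gamma\rho^2$ to the left side of \eqref{eq:contract}. It remains to choose $\rho$ small enough.
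\end{proof}

On $\Omega_1$, let $\Psi_i(w,\theta,z)$ be the state at time $t_{i+1}$ obtained from $(w,\theta)$ at time $t_i$ with the noise $\omega+K_i(w-w^i)+z$. Define $U_i(w)$ by
\[
    \Psi_i(w,\theta,0)=\big(S_i(w,K_i(w-w^i)),\,U_i(w)\theta\big)\,,
\]
so that $U_i(w^i)=U_i$. We will see that short kicks of the noise move $(w,\theta)$ along the vector fields $X_k$ and $Y_{e_k}$ with $k\in I$, where
\[
    X_k(w,\theta)\coloneqq\big(\cN_kw-\nu|k|^2e_k,\,V_k\theta\big)\,,\qquad Y_\xi(w,\theta)\coloneqq(\xi,0)\,.
\]
We call these $2|I|$ fields the \emph{generators}, and let vector fields act on functions of $(w,\theta)$ by differentiation.

\begin{lemma}\label{lem:algebra}
Let $m\geq L$.
\begin{enumerate}
    \item[(a)] If $0<|l|\leq m$, then $Y_{e_l}$ is a polynomial of size at most $m^C$ in the generators.
    \item[(b)] If $D$ is a differential operator of size at most $m$ with $D1=0$, then $\partial_1D$ is a polynomial of size at most $m^C$ in $(V_k)_{k\in I}$.
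\end{enumerate}
\end{lemma}

\begin{proof}
Allow the move $l\to l+k$ if $k\in I$, $k^\perp\cdot l\neq0$ and $|k|\neq|l|$. By Lemma \ref{lem:HM}(iii), every $l\neq0$ can be reached from $I$. In fact $\lesssim|l|$ moves suffice. If $|l|$ is large, then $l+k$ is reached from $l$ either in one move or, as in \cite[Lemma 3.2]{Stacy}, through $l+k'$ and $l+k'+k$, where $k'\in I$ is not parallel to $k$. Since $I$ generates $\Z^2$, any two neighboring lattice points far from the origin are therefore joined by boundedly many moves.

Put $\pp\coloneqq-\ii\nabla$ and $\tilde V_l\coloneqq|l|^2V_l=e_l\,(l^\perp\cdot\pp)$. Direct computation gives
\[
    [Y_{e_l},X_k]=Y_{\cN_ke_l}\,,\qquad[\tilde V_k,\tilde V_l]=(k^\perp\cdot l)\tilde V_{k+l}\,.
\]
Along allowed moves, the coefficients here and in \eqref{eq:modes} are bounded away from zero. This proves (a). It also shows that $\tilde V_l$ is a polynomial of size $\lesssim|l|$ in $(V_k)_{k\in I}$.

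For (b), it suffices to represent $\partial_1e_k\partial_b\partial^\alpha$ with $b\in\{1,2\}$ and $|k|,|\alpha|\leq m$. We have
\[
    \tilde V_{-l}\tilde V_l=-(l^\perp\cdot\pp)^2\,,\qquad\tilde V_{-2l}\tilde V_l^2=-2(l^\perp\cdot\pp)^3\,.
\]
Four choices of $l$ give all quadratic and cubic forms in $\pp$. Taking products gives every monomial of degree at least two, which settles the case $k=0$.

Let $k\neq0$. For $a\in\{1,2\}$ there is a quadratic form $Q$ with bounded coefficients such that $Q(\pp+k)-Q(\pp)=\pp_a+Q(k)$. If $T=e_kP(\pp)$ for a polynomial $P$, then
\[
    T\pp_a=[Q(\pp),T]-Q(k)T\,.
\]
So a representation of $T$ yields one of $T\pp_a$, with size larger by $\lesssim\ln m$. It remains to represent $\partial_1e_k\partial_b=-e_k(\pp_1+k_1)\pp_b$. Take a coordinate vector $l$ not parallel to $k$. Then
\[
    \tilde V_{k-l}\tilde V_l=e_k\big((k-l)^\perp\cdot(\pp+l)\big)(l^\perp\cdot\pp)\,.
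\]
On the line $\pp=tk$, the polynomial on the right equals $-(k^\perp\cdot l)^2\,t(1+t)$, while $(\pp_1+k_1)\pp_b$ equals $k_1k_b\,t(1+t)$. Hence $\partial_1e_k\partial_b$ differs from a multiple of $\tilde V_{k-l}\tilde V_l$ by $\tilde V_k$ times an affine function of $\pp$. All the coefficients involved are $\lesssim|k|^C$.
\end{proof}

Let $\cG_i$ be the space of holomorphic functions $G(w,\theta)$, defined for complex $w,\theta\in L^2_0$ with $\|w-w^i\|_i<\rho$, which are linear in $\theta$ and satisfy $\|G\|\coloneqq\sup|G(w,\theta)|/\|\theta\|<\infty$. The main ingredient of the proof of Lemma \ref{lem:key} is the next statement. It says that a suitable combination of derivatives in the noise applies a prescribed operator to the scalar and, at the same time, returns the fluid to its unperturbed state.

\begin{lemma}\label{lem:insert}
For $m\geq L$ and $i<i_*$ there is a deterministic subspace $\cE_{i,m}\subset\cH_i$ of dimension at most $m^C$ such that the following holds on $\Omega_1$. Let $D$ be a polynomial of size at most $m$ in $(V_k)_{k\in I}$, and let $G\in\cG_{i+1}$. Then there is $\cT_DG\in\cG_i$ with
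\begin{align}
    \big|\cT_DG(w,\theta)-G\big(w^{i+1},DU_i(w)\theta\big)\big|&\leq e^{-m}\|G\|\|\theta\|\,,\label{eq:insert-a}\\
    |\cT_DG(w,\theta)|&\leq e^{m^C}\max_z\big|G(\Psi_i(w,\theta,z))\big|\,,\label{eq:insert-b}
\end{align}
where the maximum is over complex $z\in\cE_{i,m}$ with $\|z\|\leq\rho^3$.
\end{lemma}

\begin{proof}
Normalize $\|G\|=\|\theta\|=1$ and write $(w',\theta')=\Psi_i(w,\theta,0)$. By Lemmas \ref{lem:reg} and \ref{lem:feedback},
\begin{equation}\label{eq:prime}
    \|w'-w^{i+1}\|_{i+1}\leq(1-\gamma/2)\rho\,,\quad|w'|_{L^{-11}},\,|w^{i+1}|_{L^{-11}}\leq L^{12}\,,\quad|\theta'|_{8s}\leq n^2\,.
\end{equation}
Note that $\Gamma\leq e^{m^C}$. We use two elementary facts. First, the linear part $Z'$ of a generator satisfies $|Z'y|_r\lesssim|\nabla y|_r$ for $r\leq1$. Consequently
\begin{equation}\label{eq:flow}
    \dot y=a(t)Z'y+R_t\quad\Longrightarrow\quad\frac{\dd}{\dd t}|y|_{r(t)}\leq|R_t|_{r(t)}\,,
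\end{equation}
provided $r(t)\in[0,1]$ decreases at a rate equal to a large constant times $|a(t)|$. In particular the flows $e^{aZ}$ of our affine vector fields are defined on analytic data for small complex $a$. Second, for such data,
\begin{equation}\label{eq:word}
    Z_1\cdots Z_dG(y)=\partial_{a_1}\cdots\partial_{a_d}\big|_{a=0}\,G\big(e^{a_dZ_d}\cdots e^{a_1Z_1}y\big)\,.
\end{equation}

\emph{Step 1: acting on the scalar only.} Let $N\geq m$ be an integer, to be chosen below as a large power of $m$. Put $\bar w=P_Nw^{i+1}$ and
\[
    \tilde X_k\coloneqq X_k-Y_{\cN_k\bar w-\nu|k|^2e_k}=\big(\cN_k(w-\bar w),\,V_k\theta\big)\,.
\]
Form $\tilde D$ from $D$ by reversing each word and replacing $V_k$ with $\tilde X_k$. Let $H(v)\coloneqq\tilde DG(v,\theta')$. The fields $\tilde X_k$ are tangent to $\{w=\bar w\}$, so
\begin{equation}\label{eq:tangent}
    H(\bar w)=G(\bar w,D\theta')\,.
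\end{equation}
Consider the set
\[
    \mathcal O\coloneqq\big\{v\ \big|\ \|v-w^{i+1}\|_{i+1}<(1-\gamma/8)\rho\,,\ |v|_s<n\big\}\,.
\]
Start from $(v,\theta')$ with $v\in\mathcal O$, and apply at most $m$ of the flows $e^{a\tilde X_k}$, with $|a|\leq\eta\coloneqq(m\Gamma)^{-1}$. By \eqref{eq:flow} for $y=(w-\bar w,\theta)$, the norm $|y|_{s/2}$ stays below $3n^2$. The total displacement in $|\cdot|_0$ is thus $\lesssim m\eta n^4$. For a large enough $\Gamma$ we stay in the domain of $G$. By \eqref{eq:word} and Cauchy's estimates, $H$ is holomorphic on $\mathcal O$ and
\begin{equation}\label{eq:H}
    \sup_{\mathcal O}|H|\leq e^{m^C}\,,\quad\text{with $C$ independent of $N$.}
\end{equation}

\emph{Step 2: resetting the fluid.} Let $\xi=P_N(w'-w^{i+1})$, $R=1+\gamma/4$, and
\[
    g(\zeta)\coloneqq H\big(w'+(\zeta-1)\xi\big)\,,\qquad|\zeta|\leq R\,.
\]
By \eqref{eq:prime}, the $|\cdot|_s$ norms of $w'-P_Nw'$ and $w^{i+1}-\bar w$ are at most
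\[
    \epsilon_N\coloneqq L^{12}\exp(-NL^{-11}/2)\,.
\]
The argument of $H$ is therefore within $6\epsilon_N$ of $w^{i+1}+\zeta(w'-w^{i+1})$. Since $R(1-\gamma/2)\leq1-\gamma/4$, it lies in $\mathcal O$ when $N\geq m^C$. Moreover $g(0)=H(\bar w+w'-P_Nw')$, and $\mathcal O$ contains a $|\cdot|_s$-ball of radius $1/\Gamma$ around $\bar w$. We have $\|D\theta'\|\leq e^{m^C}$. Hence \eqref{eq:tangent}, \eqref{eq:H} and Cauchy's estimates for $H$ and $G$ give
\[
    |g(0)-G(w^{i+1},D\theta')|\leq e^{m^C}\epsilon_N\,.
\]

We recover $g(0)$ from the derivatives $g^{(j)}(1)=Y_\xi^j\tilde DG(w',\theta')$. The function $\beta(\zeta)=(1-\zeta/R^2)/(1-\zeta)$ has $\beta(0)=1$, and $|\beta|=1/R$ on $|\zeta|=R$. Apply the residue theorem to $g\beta^N/\zeta$. Since $|\beta|\leq5$ on $|\zeta-1|=1/2$, we find constants $|c_j|\leq5^N$, independent of $g$, such that
\[
    \Big|g(0)-\sum_{j<N}c_jg^{(j)}(1)\Big|\leq R^{-N}\sup_{\mathcal O}|H|\,.
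\]
Now fix $N\leq m^C$ so large that both errors are below $e^{-m}/4$. The fields $Y_\xi$ and $\tilde X_k-X_k$ involve only frequencies up to $2N$, so Lemma \ref{lem:algebra}(a) expands them in generators. We obtain a deterministic integer $m'\leq m^C$ and
\begin{equation}\label{eq:words}
    \Big|G(w^{i+1},D\theta')-\sum_{\mathbf Z}c_{\mathbf Z}(w)\,\mathbf ZG(w',\theta')\Big|\leq\frac{e^{-m}}2\,,\qquad\sum_{\mathbf Z}|c_{\mathbf Z}(w)|\leq e^{m'}\,.
\end{equation}
Here $\mathbf Z$ runs over words of length at most $m'$ in the generators. The $c_{\mathbf Z}$ are polynomials in the Fourier coefficients of $\xi$, hence holomorphic in $w$.

\emph{Step 3: realizing a word by kicks.} Let $\tau>0$ be small and $t_*=t_{i+1}-2m'\tau$. Divide $[t_*,t_{i+1}]$ into $m'$ intervals of length $2\tau$. Given $\mathbf Z=Z_1\cdots Z_d$, define $\varphi_j\geq0$, supported in the $j$th interval and with integral one, and a path $h_j$, as follows.
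\begin{itemize}
    \item If $Z_j=X_k$, then $\varphi_j$ is the tent function of height $1/\tau$, and $h_j(t)=\varphi_j(t)e_k$.
    \item If $Z_j=Y_{e_k}$, then $\varphi_j$ is constant on its interval, and $h_j(t)=e_k\int_0^t\varphi_j$.
\end{itemize}
Let $\cE_{i,m}$ be spanned by the real and imaginary parts of all such paths. Put $z(a)=\sum_ja_jh_j$. We claim that, with $\eta=(m'\Gamma)^{-1}$, the map $a\mapsto\Psi_i(w,\theta,z(a))$ is defined and holomorphic for $|a_j|\leq\eta$, and
\begin{equation}\label{eq:kick}
    \big|\Psi_i(w,\theta,z(a))-e^{a_dZ_d}\cdots e^{a_1Z_1}(w',\theta')\big|_0\leq e^{m^C}\tau^{1/4}
\end{equation}
for all $\tau\leq\eta$, with $C$ independent of $\tau$.

On $[t_*,t_{i+1}]$ write the perturbed vorticity as $v+\psi_1+\psi_2$. Here $\psi_1$ is the increment of $\omega+K_i(w-w^i)$ since time $t_*$, so that $\|\psi_1\|\lesssim L(m'\tau)^{1/4}$, and $\psi_2$ is the part of $z(a)$ made of tents. At each time $\psi_2$ is a multiple of a single $e_k$, so $V_{\psi_2}\psi_2=0$. Let $\vartheta$ be the perturbed scalar and $y=(v,\vartheta)$. On the $j$th interval (with $a_j=0$ for $j>d$), the equations become
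\[
    \dot y=a_j\varphi_j(t)Z_j(y)+R_t\,,
\]
where, with $\tilde v=v+\psi_1$,
\[
    R_t=\big(\nu\Delta\tilde v+V_{\tilde v}\tilde v+V_{\psi_1}\psi_2+V_{\psi_2}\psi_1,\ \kappa\Delta\vartheta+V_{\tilde v}\vartheta\big)\,.
\]
By Lemma \ref{lem:reg}(b), $|y(t_*)|_{8s}\leq2n^2$. Let $r(t)$ start at $8s$ and decrease at a rate equal to a large constant times $\mu(t)\coloneqq n^2+\sum_j|a_j|\varphi_j(t)$. As long as $|y|_r\leq3n^2$, the shrinking radius absorbs every term containing a first derivative of $y$. The terms $\nu\Delta v$ and $\kappa\Delta\vartheta$ have a good sign, and the others give $\frac{\dd}{\dd t}|y|_r\lesssim\mu$. Since $\int\mu\leq n^{-3}$, we conclude that $|y|_{4s}\leq3n^2$ throughout. This bound and Lemma \ref{lem:local} give existence and holomorphy. It also gives
\[
    \int_{t_*}^{t_{i+1}}|R_t|_{2s}\,\dd t\leq e^{m^C}\tau^{1/4}\,.
\]
Taking $a=0$ shows that $|y(t_*)-(w',\theta')|_{2s}\leq e^{m^C}\tau^{1/4}$. Now \eqref{eq:kick} follows by applying \eqref{eq:flow} to the difference between $y$ and the solution of $\dot y=a_j\varphi_jZ_j(y)$ started from $(w',\theta')$.

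As in Step 1, the second point in \eqref{eq:kick} is at distance $\lesssim m'\eta n^4$ from $(w',\theta')$. For $\Gamma$ large and $\tau\leq e^{-m^C}$, both points therefore lie in the set where the vorticity is within $(1-\gamma/4)\rho$ of $w^{i+1}$ in $\|\cdot\|_{i+1}$ and the scalar has norm at most $3n^2$. On that set $G$ is $\Gamma$-Lipschitz. Define
\[
    \cT_DG(w,\theta)\coloneqq\sum_{\mathbf Z}c_{\mathbf Z}(w)\,\partial_{a_1}\cdots\partial_{a_d}\big|_{a=0}\,G\big(\Psi_i(w,\theta,z(a))\big)\,.
\]
By \eqref{eq:word}, \eqref{eq:kick} and Cauchy's estimates on $|a_j|\leq\eta$, this differs from the sum in \eqref{eq:words} by at most $e^{m^C}\tau^{1/4}$, with $C$ still independent of $\tau$. Choosing $\tau=e^{-m^{C'}}$ with a large absolute $C'$ proves \eqref{eq:insert-a}. Finally $\|h_j\|\leq\tau^{-2}$, so Cauchy's estimates on the smaller polydisc $|a_j|\leq\rho^3\tau^2/m'$ prove \eqref{eq:insert-b}.
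\end{proof}

For complex $z=(z_i)_{i<i_*}\in\bigoplus_i\cH_i$ with $\|z\|<\rho^2$, start from $(w^0,\theta_{t_0})$ and apply the maps $\Psi_i(\cdot,\cdot,z_i)$ in turn. Denote the vorticity at time $t_i$ by $w^i(z)$ and the final scalar by $F(z)$. By Lemmas \ref{lem:reg} and \ref{lem:feedback}, on $\Omega_1$ these are holomorphic in $z$, and
\begin{equation}\label{eq:upper}
    \|w^i(z)-w^i\|\leq\rho\,,\qquad\|F(z)\|\leq2^{i_*}\|\theta_0\|\,.
\end{equation}

\begin{lemma}\label{lem:slow}
If the absolute constant $c$ is small enough, there is a deterministic space $\cE=\bigoplus_i\cE_i$, with $\cE^0_i\subset\cE_i\subset\cH_i$ and $\dim\cE\leq\Gamma$, such that on $\Omega_1$ some complex $z\in\cE$ with $\|z\|\leq\rho^2/16$ satisfies
\[
    \|F(z)\|\geq e^{-nL^C}\|\theta_0\|\,.
\]
\end{lemma}

\begin{proof}
By Lemmas \ref{lem:reg}(b) and \ref{lem:commute}, we can fix $\Gamma_1=\exp(L^C)$ such that
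\[
    |\hat A_{i,j}U_i(w)\theta|_s\leq\Gamma_1\|\theta\|\qquad\text{whenever }\|w-w^i\|_i<\rho\,.
\]
Then fix $m=L^C$ so large that $e^{-m}\Gamma_1\leq n^{-30}$, and that each $B_{j'}\hat A_{i,j}$ is a polynomial of size at most $m$ in $(V_k)_{k\in I}$. This is possible by Lemma \ref{lem:algebra}(b). Using Lemma \ref{lem:insert} with this $m$, define $G_i^j\in\cG_i$ for $1\leq i\leq i_*$ and $j\in\{1,2,3\}$ by
\[
    G^j_{i_*}(w,\theta)\coloneqq\widehat{A_j\theta}(0)\,,\qquad G^j_i\coloneqq\sum_{j'}\cT_{B_{j'}\hat A_{i,j}}G^{j'}_{i+1}\,.
\]
For $f$ of any mean, set
\[
    \ell_i(f)\coloneqq\sum_jG_i^j(w^i,B_jf)\,.
\]
By \eqref{eq:factor}, $\ell_{i_*}(f)=\hat f(0)$. We show by backward induction that
\begin{equation}\label{eq:induct}
    \|G^j_i\|\leq3\Gamma_1\,,\qquad|\ell_i(f)-\hat f(0)|\leq n^{-15}|f|_s\,.
\end{equation}
This holds for $i=i_*$, after an integration by parts. Suppose it holds for all indices larger than $i$. By \eqref{eq:insert-a},
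\[
    \big|G_i^j(w,\theta)-\ell_{i+1}\big(\hat A_{i,j}U_i(w)\theta\big)\big|\leq9n^{-30}\|\theta\|\,,
\]
which gives $\|G^j_i\|\leq3\Gamma_1$. Taking $w=w^i$ and $\theta=B_jf$, and using Lemma \ref{lem:commute} and $\|B_jf\|\leq n^3|f|_s$, we get
\[
    |\ell_i(f)-\ell_{i+1}(U_if)|\leq3n^{-20}|f|_s\,.
\]
The same bound holds for the larger indices. Since \eqref{eq:scalar} conserves the mean,
\[
    \ell_i(f)-\hat f(0)=\sum_{a=i}^{i_*-1}\big(\ell_a-\ell_{a+1}\circ U_a\big)(U_{t_i,t_a}f)\,.
\]
By Lemma \ref{lem:reg}(a), this is at most $3i_*n^{-18}|f|_s$ in modulus, which proves \eqref{eq:induct}.

It remains to connect $\ell_1$ to the initial condition. By Lemma \ref{lem:local}, $\|\nabla u_t\|_\infty\lesssim Lt^{-1/2}$ for $t\leq t_1$. Lemma \ref{lem:scalar}(iii) then gives $q_t\leq2n^c$ on $[0,t_1]$. By \eqref{eq:energy},
\[
    \|\theta_{t_1}\|\geq e^{-n^{2c}}\|\theta_0\|\,,\qquad\|\theta_{t_1-s}\|\leq2\|\theta_{t_1}\|\,.
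\]
At least three quarters of $\|\theta_{t_1}\|^2$ is carried by the modes $0<|k|\leq4n^c$, so one of them has $|\hat\theta_{t_1}(k)|\geq\|\theta_{t_1}\|/n$. Choose $b$ with $k_b\neq0$, and let $f=e_{-k}\partial_b\theta_{t_1}$. Then $|\hat f(0)|\geq\|\theta_{t_1}\|/n$, while $|f|_s\leq n^5\|\theta_{t_1}\|$ by Lemma \ref{lem:reg}(b). Hence $|\ell_1(f)|\geq\|\theta_{t_1}\|/(2n)$.

Let $m_0=n^{c_0}$, where the absolute constant $c_0>0$ is so small that $m_0^C\leq n$ for the constant $C$ of Lemma \ref{lem:insert}. If $c$ is small enough, then $n^{3c}\leq m_0$, and each $B_je_{-k}\partial_b$ is a polynomial of size at most $m_0$ in $(V_l)_{l\in I}$. Using Lemma \ref{lem:insert} with $i=0$ and $m_0$, put
\[
    G_0\coloneqq\sum_j\cT_{B_je_{-k}\partial_b}G^j_1\,.
\]
By \eqref{eq:insert-a},
\[
    |G_0(w^0,\theta_{t_0})|\geq|\ell_1(f)|-9e^{-m_0}\Gamma_1\|\theta_0\|\geq e^{-n}\|\theta_0\|\,.
\]
Take $\cE_0=\cE^0_0+\cE_{0,m_0}$, and $\cE_i=\cE^0_i+\cE_{i,m}$ for $i\geq1$. Applying \eqref{eq:insert-b} once per step, we successively find $z_i\in\cE_i$ with $\|z_i\|\leq\rho^3$ such that
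\[
    |G_0(w^0,\theta_{t_0})|\leq3e^n\big(3e^{m^C}\big)^{i_*}\|F(z)\|\,.
\]
Since $\|z\|\leq\sqrt{i_*}\,\rho^3\leq\rho^2/16$, the lemma follows.
\end{proof}

Finally, we pass from this complex perturbation to the typical noise. Some care is needed, because the feedback, and hence $F$, depends on the realization around which it was built.

\begin{proof}[Proof of Lemma \ref{lem:key}]
Normalize $\|\theta_0\|=1$ and let $N=\dim\cE$. Decompose $\omega=\omega^\perp+x$, where $x$ is a standard Gaussian vector in $\cE$, with law $\mu$, independent of $\omega^\perp$. Since $\Prb(\|x\|>n^5\sqrt N)\leq n^{-10}$, it suffices to show that the event
\[
    \Omega_1\cap\big\{\|x\|\leq n^5\sqrt N\big\}\cap\big\{\|\theta_n\|<e^{-n(\ln n)^p}\big\}
\]
has probability at most $n^{-10}$. Suppose not. Then we can fix $\omega^\perp$ such that the set $E$ of those $x$ for which the event occurs has $\mu(E)>n^{-10}$.

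Let $\iota(x)=(x,w_{t_1},\dots,w_{t_{i_*}})\in\cE\oplus(L^2_0)^{i_*}$, where the vorticity is driven by $\omega^\perp+x$. The metric $d(x,y)\coloneqq\|\iota(x)-\iota(y)\|$ does not refer to any feedback. For each $x\in E$, the feedback built around $\omega^\perp+x$ defines a chart
\[
    \chi(z)\coloneqq x+\big(z_i+K_i(w^i(z)-w^i)\big)_{i<i_*}\,,\qquad z\in\cE\,,\ \|z\|<\rho^2\,.
\]
For real $z$, $F(z)$ is the scalar at time $n$ driven by $\omega^\perp+\chi(z)$. Since $w^i(z)$ depends only on $z_0,\dots,z_{i-1}$, the map $\chi$ is injective and preserves Lebesgue measure on $\cE$. By \eqref{eq:upper}, $\iota\circ\chi-\iota(x)$ extends holomorphically to the complex ball $\|z\|<\rho^2$, where it is bounded by $\Gamma$. Conversely, the formula for $\chi$ recovers $z$ from $\iota(\chi(z))-\iota(x)$ by a linear map of norm at most $\Gamma$. If $y$ is close to $x$ and we apply that linear map to $\iota(y)-\iota(x)$, we obtain a $z$ with $\chi(z)=y$, by induction on $i$.

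Let $T$ be the derivative of $\iota\circ\chi$ at $0$. By the above and Cauchy's estimates, we can fix a deterministic $\Gamma_2=\exp(L^C)\geq n^5N/\rho^2$ such that, for every $x\in E$,
\[
    \Gamma_2^{-1}\|z\|\leq\|Tz\|\leq\Gamma_2\|z\|\,,\qquad\|\iota(\chi(z))-\iota(x)-Tz\|\leq\Gamma_2\|z\|^2\quad\text{for }\|z\|\leq\rho^2/2\,,
\]
and every $y$ with $d(x,y)\leq2\eta$, where $\eta\coloneqq\Gamma_2^{-5}$, is of the form $\chi(z)$ with $\|z\|\leq2\Gamma_2\eta$. On this range of $z$, the quadratic error is at most $\eta/(2N)$.

Let $B(x)$ be the open $d$-ball of radius $\eta$. By Fubini's theorem and the symmetry of $d$,
\[
    \mu(E)=\int\bigg(\int_{E\cap B(y)}\frac{\mu(\dd x)}{\mu(B(x))}\bigg)\mu(\dd y)\,.
\]
So there are $y$ and $x\in E\cap B(y)$ with
\begin{equation}\label{eq:density}
    \mu(E\cap B(y))\geq\tfrac12n^{-10}\mu(B(x))\,.
\end{equation}
We work in the chart at this $x$, and write $y=\chi(z_y)$. Then
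\begin{gather*}
    \chi^{-1}B(y)\subset\cC\coloneqq\big\{\|T(z-z_y)\|\leq(1+1/N)\eta\big\}\,,\\
    \chi^{-1}B(x)\supset\big\{\|Tz\|<(1-1/N)\eta\big\}\,.
\end{gather*}
The volumes of these two ellipsoids differ by a factor of at most $9$. The Gaussian density varies by a factor of at most $2$ on $B(x)\cup B(y)$, because $\eta\|x\|$ is small. By \eqref{eq:density}, $\|F\|<e^{-n(\ln n)^p}$ on a subset of $\cC$ of relative volume at least $n^{-11}$.

The ellipsoid $\cC$ contains a ball of radius $\eta/\Gamma_2$ and lies in $\{\|z\|\leq\rho^2/8\}$. Apply Lemma \ref{lem:remez} to $2^{-i_*}F$, rescaled by $\rho^2/8$, with $\beta=1/\Gamma$. We obtain
\[
    \|F(z)\|\leq2^{i_*}\exp\big(-n(\ln n)^pL^{-C}\big)\qquad\text{for all complex }\|z\|\leq\rho^2/16\,,
\]
with $C$ independent of $p$. For a large enough absolute $p$, this contradicts Lemma \ref{lem:slow}.
\end{proof}

\section{Proof of Theorem \ref{thm:main}}\label{sec:proof}
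The rate $(\ln n)^p$ in Lemma \ref{lem:key} deteriorates as $n\to\infty$, so we cannot simply pass to the limit. Instead we use the lemma repeatedly, on intervals whose length is usually a fixed power of $\kappa^{-1}$. This is possible because, by \eqref{eq:energy}, its conclusion produces a time at which its hypothesis holds again.

\begin{proof}[Proof of the first case]
Choose an integer $n_0\geq\max(n_1,8,\kappa^{-1/c})$, with $n_0\lesssim\kappa^{-1/c}$, so large that
\begin{equation}\label{eq:n0}
    2\kappa^{-1}(\ln n)^p\leq(n/4)^{2c}\qquad\text{for all }n\geq n_0\,.
\end{equation}
Call a state \emph{$a$-admissible} if $\|w\|\leq\ln a$ and $q\leq a^c$. Put $\phi(t)=2t(\ln2t)^p$ for $t\geq1$, and $\phi(0)=0$. Start from an $a$-admissible state, where $a\geq n_0$. Let $T$ be the first time $t\geq n_0/2$ at which the state is $(t/2)$-admissible and $\|\theta_t\|\geq e^{-\phi(t)}\|\theta_0\|$. We claim that
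\begin{equation}\label{eq:tail}
    \Prb(T>n)\leq2n^{-9}\qquad\text{for every integer }n\geq a\,.
\end{equation}
Indeed, apply Lemma \ref{lem:key} and Lemma \ref{lem:HM}(i), enlarging $n_1$ if necessary. Outside an event of probability $2n^{-9}$, we have $\|\theta_n\|\geq e^{-n(\ln n)^p}\|\theta_0\|$, and $\|w_t\|\leq\ln(n/4)$ on $[n/2,n]$. By \eqref{eq:energy}, some $t\in[n/2,n]$ then has $\kappa q_t^2\leq2(\ln n)^p$. By \eqref{eq:n0}, the state at that time is $(t/2)$-admissible. Also $n(\ln n)^p\leq\phi(t)$. Hence $T\leq n$.

Now let $w_0$ and $\theta_0\neq0$ be arbitrary. By parabolic smoothing, Lemma \ref{lem:scalar}(iii) and \eqref{eq:energy}, we have $\theta_1\neq0$ and $q_1<\infty$. So the state at time $1$ is $a_1$-admissible for some finite random $a_1\geq n_0$. Starting at time $1$, iterate the construction above using the strong Markov property. This divides time into stages of lengths $T_1,T_2,\ldots\geq n_0/2$. During the $j$th stage $\ln\|\theta_t\|$ decreases by at most $\phi(T_j)$, and the next stage starts from an $a_{j+1}$-admissible state, where $a_{j+1}=\max(n_0,T_j/2)$.

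Let $\Delta_j=T_j$ if $T_j>a_j+1$, and $\Delta_j=0$ otherwise. By \eqref{eq:tail}, the conditional second moment of $\phi(\Delta_j)$ given the preceding stages is bounded by an absolute constant. The strong law for martingale differences gives
\[
    \limsup_{J\to\infty}\frac1J\sum_{j\leq J}\phi(\Delta_j)\leq C\quad\text{a.s.}
\]
Moreover $T_{j+1}\leq\max(2n_0,\frac34T_j,\Delta_{j+1})$, so
\[
    \phi(T_{j+1})\leq\phi(2n_0)+\tfrac34\phi(T_j)+\phi(\Delta_{j+1})\,.
\]
Summing over $j$, we find $\limsup_JJ^{-1}\sum_{j\leq J}\phi(T_j)\leq C\phi(2n_0)$ almost surely. The first $\lceil2t/n_0\rceil$ stages cover $[1,t]$, and $\|\theta_t\|$ is nonincreasing. Therefore
\[
    \lambda_\kappa(\theta_0)\geq-C\frac{\phi(2n_0)}{n_0}\geq-C_0\Big(\ln\frac2\kappa\Big)^p\quad\text{a.s.}\qedhere
\]
\end{proof}

\begin{proof}[Proof of the second case]
We check that Lemma \ref{lem:key} holds for $n\geq\max(n_1,(\epsilon\kappa)^{-1})$, where $n_1$ now also depends on $b$. The proof above then applies with $n_0\asymp(\epsilon\kappa)^{-1/c}$.

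The variable $w$ now ranges over $H_I$ and solves a linear equation, for which Lemma \ref{lem:local} and Lemma \ref{lem:HM}(i) are elementary. Our estimates on the scalar use only bounds on $|u_t|_r$, $\|\nabla u_t\|_\infty$ and $\|\operatorname{Im}u_t\|_\infty$, at radii $r$ which tend to zero as $n\to\infty$. Adding the real, uniformly analytic field $b_t$ preserves these bounds. Hence Lemmas \ref{lem:reg} and \ref{lem:commute} are unchanged. Lemma \ref{lem:feedback} holds with $\Omega_1=\Omega_0$, $K_i=0$ and $\|\cdot\|_i=\|\cdot\|$, because $\nu\delta\geq\gamma$.

In Lemma \ref{lem:insert} we now have $\cN_k=0$ and $X_k=(-\nu|k|^2e_k,\epsilon V_k\theta)$, and the term $-b_t\cdot\nabla\vartheta$ becomes part of $R_t$. Only the fields $Y_\xi$ with $\xi\in H_I$ occur, so Lemma \ref{lem:algebra}(a) is not needed. Lemma \ref{lem:algebra}(b) uses only moves with $k^\perp\cdot l\neq0$, and these connect $\Z^2\setminus\{0\}$ whenever $\operatorname{Span}_\Z(I)=\Z^2$, by \cite[Lemma 3.2]{Stacy}. Finally, since $\epsilon\geq1/n$, a polynomial of size $m\geq L$ in the $V_k$ has size at most $2m^2$ in the $\epsilon V_k$. This affects only the absolute constants $C$, and the rest of Section \ref{sec:key} applies as written.
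\end{proof}

\appendix
\section{Auxiliary Estimates}\label{sec:appendix}
The first two lemmas are standard smoothing estimates in the style of \cite{FT}. We include proofs because we need them for complex data. Here and above, differential inequalities are justified by Galerkin approximation.

\begin{lemma}\label{lem:local}
Let $R\geq1$, and let $T$ be a sufficiently small multiple of $R^{-4}$, depending on $\nu$ and $I$. Consider complex data $(w_0,\omega)$, where $\omega$ is a continuous path in $H_I$ starting at $0$, with $\|w_0\|+\sup_{t\leq T}\|\omega_t\|<R$. Then \eqref{eq:sns} has a unique solution on $[0,T]$, and it is holomorphic in the data. Two such solutions, with data at distance $d$ in this norm, satisfy $\|e^{2\sqrt t|\nabla|}(w_t-w'_t)\|\lesssim d$. In particular,
\[
    |w_t-w_t'|_{\sqrt t}\lesssim dt^{-1/2}\,,\qquad|w_t|_{\sqrt t}\lesssim Rt^{-1/2}\,,\qquad\|\cK(w_t-w'_t)\|_\infty\lesssim dt^{-1/4}\,.
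\]
\end{lemma}

\begin{proof}
Solve the mild equation by contraction in the norm $\sup_{t\leq T}\|e^{2\sqrt t|\nabla|}w_t\|$. The solution of the linear equation has norm $\lesssim\|w_0\|+\sup\|\omega_t\|$. Write $V_wf=-\operatorname{div}(f\cK w)$. The embeddings $H^1\subset L^4$ and $L^{4/3}\subset H^{-1/2}$, applied to the moduli of the Fourier coefficients, give
\[
    \|e^{r|\nabla|}V_wf\|_{H^{-3/2}}\lesssim\|e^{r|\nabla|}w\|\,\|e^{r|\nabla|}f\|\,.
\]
Since $|k|^{3/2}e^{2\sqrt t|k|-\nu t|k|^2}\lesssim t^{-3/4}$, the bilinear Duhamel term has norm $\lesssim T^{1/4}$. The fixed point is therefore holomorphic and Lipschitz in the data. The last three bounds follow from the Cauchy--Schwarz inequality.
\end{proof}

\begin{lemma}\label{lem:scalar}
Let $\theta_t$ solve \eqref{eq:scalar} with a complex divergence-free velocity.
\begin{enumerate}
    \item[(i)] We have $\frac{\dd}{\dd t}\ln\|\theta_t\|\leq\|\operatorname{Im}u_t\|_\infty^2/(4\kappa)$.
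    \item[(ii)] If $r(t)\geq0$, $0\leq\dot r\leq M$ and $|u_t|_{r(t)}\leq M$, then $\ln|\theta_t|_{r(t)}$ and $\ln\|e^{r(t)|\nabla|}\theta_t\|$ both increase at rate at most $M^2/\kappa$.
    \item[(iii)] If $u_t$ is real, then $\frac{\dd}{\dd t}\ln q_t\leq\|\nabla u_t\|_\infty$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (i), the real part of $u_t$ drops out of the energy identity, which leaves the upper bound $\|\operatorname{Im}u_t\|_\infty q_t-\kappa q_t^2$. For (ii), in either norm the growing radius and the transport term each cost at most $M$ times one derivative, and $2Mx-\kappa x^2\leq M^2/\kappa$. For (iii), combine
\[
    \tfrac12\tfrac{\dd}{\dd t}\|\nabla\theta_t\|^2\leq-\kappa\|\Delta\theta_t\|^2+\|\nabla u_t\|_\infty\|\nabla\theta_t\|^2
\]
with \eqref{eq:energy} and $\|\nabla\theta_t\|^2\leq\|\theta_t\|\|\Delta\theta_t\|$.
\end{proof}

The next lemma collects the results of Hairer and Mattingly that we use. Its three parts are taken from Lemma 4.10, Section 4.6 and Proposition 4.4 of \cite{HM}, respectively. Up to sign, the control in (ii) is the one defined in \cite[(4.15)]{HM}.

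\begin{lemma}\label{lem:HM}
In the first case of Theorem \ref{thm:main}, there is $\eta_0>0$ such that the following statements hold for all $w_0\in L^2_0$.
\begin{enumerate}
    \item[(i)] For every integer $j\geq0$,
    \[
        \E\exp\Big(\eta_0\sup_{j\leq t\leq j+1}\|w_t\|^2\Big)\lesssim\exp\big(\eta_0e^{-\nu j}\|w_0\|^2\big)\,.
    \]
    \item[(ii)] For every $\xi\in L^2_0$ with $\|\xi\|\leq1$ there is a random, not necessarily adapted, $H_I$-valued path $h$ with the following property. Let $\xi_t$ be the derivative of $w_t$ with respect to $(w_0,\omega)$ in the direction $(\xi,h)$, and let $J_{t,t'}$ be the derivative of $w_{t'}$ with respect to $w_t$. Then, for every integer $j\geq0$,
    \[
        \E\|\xi_j\|^{10}\lesssim2^{-j}e^{\eta_0\|w_0\|^2}\,,\qquad\|\dot h\|_{L^2([j,j+1])}\lesssim\|J_{j,j+1/2}\,\xi_j\|\,.
    \]
    \item[(iii)] Every point of $\Z^2\setminus\{0\}$ can be reached from $I$ by finitely many moves $l\to l+k$ with $k\in I$, $k^\perp\cdot l\neq0$ and $|k|\neq|l|$.
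\end{enumerate}
\end{lemma}

Finally, we need a Remez inequality in which the dimension enters only through its logarithm.

\begin{lemma}\label{lem:remez}
Let $F$ be a holomorphic map from $\{\|z\|<8\}\subset\C^N$ to a Hilbert space, with $\|F\|\leq1$, and let $\beta,\epsilon\in(0,1/2]$. Let $\cC$ be a compact convex subset of the closed unit ball of $\R^N$ which contains a ball of radius $\beta$. If $\|F\|\leq\epsilon$ on a subset of $\cC$ of relative volume at least $\beta$, then
\[
    \ln\|F(z)\|\leq\frac{\ln\epsilon}{C(\ln(N/\beta))^2}\qquad\text{for all complex }\|z\|\leq1/2\,.
\]
\end{lemma}

\begin{proof}
First let $g$ be holomorphic on the disc $|\zeta|<2$, with $\|g\|\leq1$. Suppose $\|g\|\leq\epsilon'<1$ on a compact set $E\subset[-1,1]$ of positive length. Let $P(\zeta)$ be the average over $t\in E$ of the Green function $\ln\big|\frac{4-t\zeta}{2(\zeta-t)}\big|$. Then $P$ is continuous, harmonic off $E$, and zero on the boundary. Moreover $P\leq\ln(6e/|E|)$ everywhere, and $P\geq\ln(5/4)$ for $|\zeta|\leq1$. Since $\ln\|g\|$ is subharmonic, the maximum principle gives
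\begin{equation}\label{eq:one-d}
    \ln\|g(\zeta)\|\leq\frac{\ln(5/4)}{\ln(6e/|E|)}\ln\epsilon'\qquad\text{for }|\zeta|\leq1\,.
\end{equation}

We apply \eqref{eq:one-d} three times, to restrictions of $F$ to complex lines. Given $z\in\cC$, polar coordinates around $z$ show that there is a segment $[z,z']\subset\cC$ on which $\|F\|\leq\epsilon$ on a set of relative length at least $\beta/(2N)$. So \eqref{eq:one-d}, for $g(\zeta)=F(z+\zeta(z'-z))$, bounds $F$ on $\cC$, with a loss of $C\ln(N/\beta)$ in the exponent. Next, join any point of the real unit ball to the center of the ball inside $\cC$. A fraction at least $\beta/2$ of this segment lies in $\cC$. This bounds $F$ on the real unit ball, with a further loss of $C\ln(1/\beta)$. Finally, for $z=z'+\ii z''$ with $\|z\|\leq1/2$, apply \eqref{eq:one-d} to $F(z'+\zeta z'')$, with $E=[-1,1]$ and $\zeta=\ii$.
\end{proof}

\end{document}
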